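\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbf A}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
\newcommand{\bS}{\mathbf S}
\newcommand{\bT}{\mathbf T}
\newcommand{\Apt}{\mathcal A}
\newcommand{\Bd}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ft}{\mathfrak t}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\wild}{\mathrm w}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
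\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Uniform bounds for characters]{Uniform bounds for all irreducible characters
of reductive groups over non-archimedean local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a non-archimedean local field of any
characteristic. We prove that near a compact regular element $\gamma$, the character of
every irreducible representation of $G$ is a sum of boundedly many characters of the torus
through $\gamma$. Neither the bound nor the neighborhood depends on the representation.
Up to an explicit factor measuring wild ramification, the bound is $(q/D(\gamma))^A$, where
$A$ depends only on the rank. The conjecture of Kim, Shin and Templier on
$\Theta_\pi(\gamma)/\deg(\pi)$ follows for all such groups and all discrete series.
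\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over a non-archimedean local field $k$ whose residue
field has $q$ elements and characteristic $p$. The character $\Theta_\pi$ of an irreducible
smooth representation $\pi$ of $G$ is given by a locally constant function on the regular
semisimple set, whatever the characteristic of $k$ \cite{HC,MS}. We are concerned with the
size of its values when $\pi$, and also $k$ and $G$, are allowed to vary.

Kim, Shin and Templier conjectured that for each regular $\gamma$ the ratio
$\Theta_\pi(\gamma)/\deg(\pi)$ tends to zero as $\pi$ runs through unitary supercuspidal
representations of growing formal degree \cite[Conjecture 4.1]{KST1}. They also asked whether
this persists for discrete series. Their main theorem is an estimate
\begin{equation}\label{eq:KST}
 D(\gamma)^A\,|\Theta_\pi(\gamma)|\le C\deg(\pi)^{1-\kappa},
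\end{equation}
where $D$ is the Weyl discriminant and $A,C,\kappa>0$ depend on $G$. It assumes that $k$ has
characteristic zero, that $p$ is large, that $\pi$ comes from Yu's construction \cite{Yu},
and that $\gamma$ lies in a parahoric subgroup. Elliptic elements are studied further in
\cite{KST2}.

Fr\k{a}czyk \cite{Fr} bounded the irreducible characters of compact $p$-adic groups
independently of the representation. From this Szumowicz \cite{Sz} deduced that
$\Theta_\pi(\gamma)$ is bounded, for fixed regular $\gamma$, as $\pi$ runs through the
compactly induced supercuspidal representations of a semisimple group in characteristic zero.
For elliptic $\gamma$ her bound is an explicit multiple of $D(\gamma)^{-1}$. Related recent
work includes bounds for the character of a fixed tempered representation in arbitrary
characteristic \cite{AGKS}, and uniform support bounds for supercuspidal matrix coefficients
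in characteristic zero \cite{GLMS}.

Our main result (Theorems \ref{thm:main} and \ref{thm:tempered}) gives \eqref{eq:KST} with
$\kappa=1$, with no hypothesis on $k$, $p$, $G$ or $\pi$, and with constants which are
controlled as the field and the group vary. There is a constant $A$, \emph{depending only on
the rank of $G$}, such that
\begin{equation}\label{eq:intro}
 |\Theta_\pi(\gamma)|\le\bigl(q^{1+\wild(G)}/D(\gamma)\bigr)^A
\end{equation}
for every irreducible smooth $\pi$ and every regular $\gamma$ lying in a compact subgroup.
In fact $\Theta_\pi(\gamma)$ is a sum of at most that many roots of unity. The integer
$\wild(G)$ is defined in \eqref{eq:wild}. It vanishes whenever $G$ splits over a tame
extension, unless $k$ has characteristic zero, $p\le3$ and $G$ is not simply laced. When it
vanishes, we obtain
\[
 D(\gamma)^{2A}\,|\Theta_\pi(\gamma)|\le1
\]
for all regular topologically unipotent $\gamma$, an inequality with no dependence on the
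field. For tempered $\pi$ there is a similar bound at every regular element, compact or not.
This proves the conjecture, and its extension to discrete series, over every non-archimedean
local field. We do not obtain the optimal power $D(\gamma)^{-1/2}$; see \S\ref{sub:open}.

The proof uses no classification of $\pi$, and no compact induction. The compact open
subgroups in it are attached to the torus $T$ containing $\gamma$. We expand
$t\mapsto\Theta_\pi(\gamma t)$ in characters $\chi$ of a small subgroup of $T$. To each $\chi$
we attach an idempotent $e_\chi$ of the Hecke algebra, in such a way that the coefficient of
$\chi$ is the trace of $\gamma$ on $e_\chi V_\pi$. The construction imitates Howe's
factorization \cite{Ho,Ka} and the subgroups of Roche \cite{Ro} and Yu \cite{Yu}. Since only
an upper bound is wanted, every depth may be changed by a bounded amount. This freedom lets us
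treat wildly ramified tori. The intertwining of the $e_\chi$ is then estimated one level at a
time, as in \cite{AR,Yu}, with an elementary lemma valid in all characteristics in place of
genericity conditions. Finally we adapt Bernstein's proof of uniform admissibility \cite{Be}
to bound $\sum_\chi\dim e_\chi V_\pi$ independently of the depth of $\pi$.

\subsection*{Notation and Conventions}
Let $\nu$ be the valuation on $\bar k$ with $\nu(k^\times)=\mathbb Z$, put $|c|=q^{-\nu(c)}$,
and let $\varpi$ be a uniformizer of $k$. Fix a character $\psi$ of $k$ which is trivial on
$\cO_k$ but not on $\varpi^{-1}\cO_k$. Algebraic groups are written in boldface, and
$G=\bG(k)$. Representations are smooth and complex. The rank $\ell$ of $\bG$ is the dimension
of a maximal torus.

Let $E_0$ be the splitting field of the quasi-split inner form of $\bG$, and write $\fd$ for
the different. Put $\epsilon=\nu(6)$ if $k$ has characteristic zero and $\bG$ is not simply
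laced, and $\epsilon=0$ otherwise. Set
\begin{equation}\label{eq:wild}
 \wild(G)=\lfloor\nu(\fd_{E_0/k})\rfloor+\epsilon .
\end{equation}
``Regular'' means regular semisimple. For regular $\gamma$ in a maximal torus with absolute
root system $\Phi$, put
\[
 D(\gamma)=\prod_{\alpha\in\Phi}|1-\alpha(\gamma)|,\qquad
 \Delta(\gamma)=q^{1+\wild(G)}\prod_{\alpha\in\Phi}\max(1,|1-\alpha(\gamma)|^{-1}).
\]
We call an element $t$ of the torus \emph{bounded} if $|\alpha(t)|=1$ for all $\alpha$, that
is, if it is compact modulo the center. For bounded $\gamma$ we have
$\Delta(\gamma)=q^{1+\wild(G)}/D(\gamma)$.

\emph{All implied constants depend only on $\ell$.} By the Jordan--Zassenhaus theorem there are
finitely many isomorphism classes of pairs consisting of a root datum of rank $\ell$ and a
finite group of its automorphisms containing the Weyl group. We fix an invariant scalar product
for each class and use it to metrize extended buildings. A quantity depending only on such a
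pair is $O(1)$. This applies to the degree of the splitting field of a maximal torus, and to
the geometry of the lattice of $k$-rational cocharacters of a maximal torus.

\section{Characters of tori and the construction of idempotents}\label{s:construction}

From here until \S\ref{sub:estimates} we fix a bounded regular element $\gamma$. Let $\bT$ be
the maximal torus containing it, $\Phi$ its root system, $E$ its splitting field, and
$\Gamma=\Gal(E/k)$. Let $T^{\mathrm b}$ be the group of bounded elements of $T$. Choose a
$\Gamma$-fixed point $y$ in the apartment $\Apt(\bT)$ of the extended building $\Bd(\bG,E)$,
and an integer $b$ with
\begin{equation}\label{eq:b}
 b\ge\max\bigl(1,\ \epsilon,\ \nu(\fd_{E/k}),\ \max_{\alpha\in\Phi}\nu(\alpha(\gamma)-1)\bigr).
\end{equation}
Put $n=c_0b$, where $c_0$ is a large integer depending only on $\ell$. Finitely many quantities
of size $O(b)$ occur below. Their implied constants do not depend on $c_0$, and we take $c_0$
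so large that all these quantities are less than $n/10$.

Choose $\theta\in\fd_{E/k}^{-1}$ of trace $1$. Then $\Psi(c)=\psi(\Tr_{E/k}(\theta c))$ is a
character of $E$ which extends $\psi$ and is trivial on $\cO_E$. Using an integral basis of
$E$ and its dual basis for the trace form, one sees that
\begin{equation}\label{eq:lattice}
 \varpi^b\fq\subset\cO_E\cdot\fq^\Gamma
\end{equation}
for every $\Gamma$-stable $\cO_E$-lattice $\fq$ in the base change of a $k$-vector space.

\subsection{Moy--Prasad filtrations}
Let $\bL$ be a connected reductive $k$-group which splits over $E$, with Lie algebra $\fl$.
For $z\in\Bd(\bL,E)$ and $s\ge0$, let $\bL(E)_{z,s}$ be the subgroup of \cite{MP}, normalized
using $\nu$. The filtration of $\fl(E)$ is given by a valuation $\nu_z$, and we also write
$\nu_z$ for the dual valuation on $\fl^*(E)$. If $z$ is $\Gamma$-fixed and $s>0$, we
\emph{define} $L_{z,s}=L\cap\bL(E)_{z,s}$. For tori we omit $z$. The building of a reductive
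subgroup containing an $E$-split maximal torus is regarded as a union of apartments of
$\Bd(\bL,E)$. We write $\wt\bL$ for the simply connected cover of the derived group of $\bL$.
The group $\bL$ acts on $\wt\bL$ by conjugation, and points of $\Bd(\bL,E)$ define filtrations
of $\wt\bL(E)$.

For two points $z,z'$, possibly equal, and $s>0$, put
\[
 Q_s=\bL(E)_{z,s}\cap\bL(E)_{z',s},\qquad \fq_s=\fl(E)_{z,s}\cap\fl(E)_{z',s}.
\]
We use the following standard facts on split groups.
\begin{itemize}
\item[(F1)] Relative to any apartment containing $z$ and $z'$, the group $Q_s$ is the product
of its intersections with the torus and the root groups. There is a canonical isomorphism
$\log:Q_s/Q_{2s}\to\fq_s/\fq_{2s}$. It is compatible with changing $s$, with forgetting one of
the points, with conjugation, with $\Gamma$, and with the inclusions and covers above.
\item[(F2)] If $h\in\bL(E)_{z,\mu}$ and $v\in\wt\bL(E)_{z,s}$ with $\mu,s>0$, and $Z$
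represents $\log v$, then $[h,v]=hvh^{-1}v^{-1}$ has depth at least $s+\mu$, and
$\log[h,v]\equiv\Ad(h)Z-Z$ modulo depth $2s+\mu$.
\item[(F3)] Depths at $z$ and at $z'$ differ by $O(\dist(z,z'))$.
\end{itemize}
Indeed, over a suitable valued extension of $E$, the groups at $z$ become congruence subgroups
of a Chevalley model, and $\log$ is the usual linearization. In formal coordinates the
commutator is a power series with integral coefficients. It vanishes for $h=1$ and for $v=1$,
and its part linear in $v$ is $\Ad(h)-1$. This gives (F2).

A linear form $\xi$ on the Lie algebra of a split maximal torus is always extended by zero on
the root spaces. Its valuation $\nu(\xi)=\nu_z(\xi)$ is the same for all $z$ in the apartment.
Put $H_\alpha=d\alpha^\vee(1)$. In terms of a Chevalley basis and its dual basis,
\begin{equation}\label{eq:root}
 u_\alpha(c)\xi-\xi=\pm c\,\xi(H_\alpha)X_{-\alpha}^*.
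\end{equation}
This vector has weight $\alpha$, and its valuation at $z$ is $\nu(\xi(H_\alpha))$ plus the
depth of $u_\alpha(c)$ at $z$.

\begin{lem}\label{lem:cell}
Let $\bM\subset\bL_E$ be a connected reductive subgroup containing a split maximal torus $\bS$.
If an element $u^-tu^+$ of a big cell of $\bL(E)$ relative to $\bS$ normalizes $\bM$, then
$u^\pm\in\bM(E)$.
\end{lem}

\begin{proof}
Write the element as $hw_0$, where $h\in\bM(E)$ and $w_0$ normalizes $\bS$ and $\bM$ and
preserves the positive roots of $\bM$. If $h\in B_M^-wB_M^+$, then $hw_0\in B^-ww_0B^+$, so
$ww_0$ is trivial in the Weyl group. Thus $w$ preserves the positive roots of $\bM$. Hence
$w$ and $w_0$ are both trivial, and the element lies in the big cell of $\bM$.
\end{proof}

\subsection{Galois descent with bounded loss}
In this subsection $z$ and $z'$ are $\Gamma$-fixed.

\begin{lem}\label{lem:descent}
Let $\Gamma$ and $Q=\bigcup_{s>0}Q_s$ act compatibly on a set. Let $P$ be a point with
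stabilizer $Q\cap\bM(E)$, where $\bM$ is either trivial or a connected reductive $E$-subgroup
containing a split maximal torus whose apartment contains $z$ and $z'$. If $s>2b$ and
$\sigma P\in Q_sP$ for all $\sigma\in\Gamma$, then $Q_{s-b}P$ contains a $\Gamma$-fixed point.
\end{lem}

\begin{proof}
Write $\sigma P=g_\sigma P$ with $g_\sigma\in Q_s$, and let $Z_\sigma$ represent
$\log g_\sigma$. Since $g_{\sigma\tau}^{-1}\sigma(g_\tau)g_\sigma$ fixes $P$,
\[
 \sigma Z_\tau+Z_\sigma-Z_{\sigma\tau}\in(\fm\cap\fq_s)+\fq_{2s}.
\]
Multiply by $\sigma\tau(\theta)$ and sum over $\tau$. For $Z=\sum_\tau\tau(\theta)Z_\tau\in\fq_{s-b}$
we get $\sigma Z+Z_\sigma-Z\in(\fm\cap\fq_{s-b})+\fq_{2s-b}$. Take $g\in Q_{s-b}$ with
$\log g=Z$. Then $g^{-1}\sigma(g)g_\sigma\in Q_{2s-2b}(Q\cap\bM(E))$, so
$\sigma(gP)\in Q_{2s-2b}\,gP$. Thus $gP$ satisfies the hypotheses with $2s-2b$ in place of $s$.
On iterating, the depths tend to infinity and the product of the corrections converges to some
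$g_\infty\in Q_{s-b}$. We have $\sigma(g_\infty P)\in Q_t\,g_\infty P$ for all $t$. As
stabilizers are closed, $g_\infty P$ is $\Gamma$-fixed.
\end{proof}

\begin{cor}\label{cor:log}
For $s>2b$, the groups $Q_s^\Gamma$ and $\fq_s^\Gamma$ have the same image in
$\fq_s/\fq_{2s-b}$.
\end{cor}

\begin{proof}
If $Z$ represents the logarithm of a rational element, then $\sum_\sigma\sigma(\theta Z)$ is
rational and congruent to $Z$ modulo $\fq_{2s-b}$. Conversely, if $Z$ is rational and
$\log g=Z$, then $\sigma g\in Q_{2s}g$. Apply Lemma \ref{lem:descent} to $Q$ acting on itself.
\end{proof}

\subsection{The datum attached to a character}\label{sub:datum}
Let $\chi$ be a character of $T_n$. We define connected reductive $k$-subgroups
\[
 \bG=\bG^0\supsetneq\bG^1\supsetneq\dots\supsetneq\bG^d\supset\bT
\]
with root systems $\Phi^i$. Let $\wt\bT^i\subset\wt\bG^i$ be the maximal torus mapping to
$\bT$. Pull-backs of $\chi$ are again written $\chi$.

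Suppose $\bG^i$ is defined. Let $r_i$ be the least integer $\ge n$ such that $\chi$ is trivial
on $\wt T^i_{r_i}$. If $r_i\le4^{|\Phi^i|}n$, we stop and put $d=i$. This happens at the latest
when $\Phi^i$ is empty.

Otherwise put $s=r_i/2+b$. By Corollary \ref{cor:log}, $\log$ identifies
$\wt T^i_s/\wt T^i_{r_i}$ with the corresponding quotient of lattices in $\wt\ft^i$. So $\chi$
is given there by $\psi\circ\xi_i$, for a $k$-linear form $\xi_i$ on $\wt\ft^i$, which we fix.
By \eqref{eq:lattice} and the minimality of $r_i$,
\begin{equation}\label{eq:xi}
 -r_i-b\le\nu(\xi_i)=\min_{\alpha\in\Phi^i}\nu(\xi_i(H_\alpha))\le-r_i .
\end{equation}
Hence
\[
 \phi_i(v)=\Psi(\xi_i(\log v))
\]
is a character of $\wt G^i_{y,r_i/2+b}$, and it agrees with $\chi$ on $\wt T^i_{r_i/2+b}$.
Choose $\beta_i\in\{0,\epsilon,\dots,|\Phi|\epsilon\}$ such that none of the numbers
$\nu(\xi_i(H_\alpha))-\nu(\xi_i)$ lies in $(\beta_i,\beta_i+\epsilon]$, and put
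\begin{equation}\label{eq:Phi}
 \Phi^{i+1}=\{\alpha\in\Phi^i:\ \nu(\xi_i(H_\alpha))>\nu(\xi_i)+\beta_i\}.
\end{equation}
This is a proper, symmetric, $\Gamma$-stable subset of $\Phi^i$. Let $\bG^{i+1}$ be generated
by $\bT$ and the root groups indexed by $\Phi^{i+1}$. It is defined over $k$.

\begin{lem}
The group $\bG^{i+1}$ is reductive, with root system $\Phi^{i+1}$.
\end{lem}

\begin{proof}
As $\Phi^{i+1}$ is symmetric, it suffices that it be closed in $\Phi^i$, or more generally that
$\bG^{i+1}$ contain no further root group \cite[\S3]{BT}.

Suppose $k$ has characteristic zero. If $\alpha,\alpha'\in\Phi^{i+1}$ and
$\alpha+\alpha'\in\Phi^i$, then $6H_{\alpha+\alpha'}\in\mathbb ZH_\alpha+\mathbb ZH_{\alpha'}$,
and the factor $6$ is not needed in the simply laced case. By the choice of $\beta_i$, it
follows that $\alpha+\alpha'\in\Phi^{i+1}$.

Suppose $k$ has characteristic $p$. The $Y\in X_*(\wt\bT^i)\otimes\mathbb F_p$ with
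$\nu(\xi_i(Y))>\nu(\xi_i)$ form an $\mathbb F_p$-subspace. Choose a linear form $\xi$ on
$\wt\ft^i(E)$ whose kernel in $X_*(\wt\bT^i)\otimes\mathbb F_p$ is this subspace. By
\eqref{eq:root}, the root groups fixing $\xi$ are exactly those indexed by $\Phi^{i+1}$. So
$\bG^{i+1}$ fixes $\xi$ and contains no other root group.
\end{proof}

This completes the recursion. Put
\[
 \bH=\bG^d,\qquad m=4^{|\Phi^d|}n=O(n).
\]
Then $r_0\ge\dots\ge r_d$, $r_d\le m$, and $r_i>16m$ for $i<d$. We call
$(\Phi^0,\dots,\Phi^d;\beta_0,\dots,\beta_{d-1})$ the \emph{shape} of $\chi$. There are $O(1)$
shapes.

\begin{lem}\label{lem:inv}
Let $i<d$, $i\le l\le d$, $z\in\Apt(\bT)$, $\mu\ge0$ and $h\in\bG^l(E)_{z,\mu}$. Then
\[
 \nu_z(h\xi_i-\xi_i)\ge\mu-\max(r_l,r_i/2)-3b .
\]
\end{lem}

\begin{proof}
Let $s=\max(r_l,\lceil r_i/2\rceil+b)$. On $\wt T^l_s$ we have $\phi_i=\chi=1$. By Corollary
\ref{cor:log} and \eqref{eq:lattice}, $\nu(\xi_i(H_\alpha))\ge-s-b$ for $\alpha\in\Phi^l$.
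So the inequality holds for root elements by \eqref{eq:root}, and it is trivial for elements of
the torus. The elements of $\bG^l(E)_{z,\mu}$ satisfying it form a group.
\end{proof}

\subsection{Construction of $e_\chi$}\label{sub:idem}
Put $s_i=r_i/2+2b$ for $i<d$, and put $s_d=m$ and $\phi_d=1$. Lemma \ref{lem:inv} shows:
\begin{equation}\label{eq:fix}
 \text{for $i<l$, the image of $\wt G^l_{y,s_l-b}$ normalizes the pair $(\wt G^i_{y,s_i},\phi_i)$.}
\end{equation}
Indeed $(s_l-b)+s_i\ge\max(r_l,r_i/2)+3b$. The group $T^{\mathrm b}$ normalizes all these
pairs, since it fixes the $\xi_i$.

Give compact groups the Haar measure of mass one. Let $e_i$ be the push-forward to $G$ of the
measure $\ol{\phi_i(v)}\,dv$ on $\wt G^i_{y,s_i}$, and let $e_T$ be the measure
$\ol{\chi(t)}\,dt$ on $T_n$. These are commuting idempotents under convolution. Set
\[
 e_\chi=e_Te_d\cdots e_0,\qquad
 J_\chi=T_n\cdot\im\wt G^d_{y,s_d}\cdots\im\wt G^0_{y,s_0},
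\]
where $\im$ denotes the image in $G$. The covers induce isomorphisms on root spaces. So Corollary
\ref{cor:log} and successive approximation give $G^i_{y,s}=T_s\cdot\im\wt G^i_{y,s}$ for
$s\ge n$. Thus $J_\chi$ is a compact open subgroup containing $H_{y,m}$.

Only the $\chi$ with $e_\chi\ne0$ will matter. For these, each factor of $J_\chi$ acts on the
line $\mathbb Ce_\chi$ by scalars. So $e_\chi$ is the idempotent of a character
$\phi=\phi_\chi$ of $J_\chi$, which extends $\chi$ and pulls back to each $\phi_i$. The
idempotent $e_\chi$ commutes with $T^{\mathrm b}$.

\section{Lemmas on filtration subgroups}

\subsection{Conjugation into the torus}

\begin{lem}\label{lem:conj}
Let $(\bL,\bS)$ be $(\bG,\bT)$ or $(\wt\bG^i,\wt\bT^i)$. Let $\delta\in\gamma T_n$, $s\ge n$
and $v\in L_{y,s}$. There are $u\in L_{y,s-b}$ and $t\in S_s$ such that
$(\delta^{-1}u^{-1}\delta)vu=t$, and such that $\log t$ is congruent modulo depth $2s-3b$ to the
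toral component of $\log v$.
\end{lem}

\begin{proof}
By Corollary \ref{cor:log}, $\log v$ is congruent modulo depth $2s-b$ to a rational vector
$Z_0+Z_1$, with $Z_0$ toral and $Z_1$ in the sum of the root spaces. By \eqref{eq:b}, the
vector $U=-(1-\Ad\delta^{-1})^{-1}Z_1$ has depth at least $s-b$. Choose $u_1\in L_{y,s-b}$ and
$t_1\in S_s$ whose logarithms are congruent to $U$ and $Z_0$ modulo depth $2s-3b$. Then
$(\delta^{-1}u_1^{-1}\delta)vu_1=t_1v_1$ with $v_1\in L_{y,2s-3b}$. Repeat with $\delta t_1$
and $v_1$, and pass to the limit.
\end{proof}

In particular, every element of $\gamma G_{y,n}$ is conjugate under $G_{y,n-b}$ to an element
of $\gamma T_n$, and so is regular. That element of $\gamma T_n$ is unique, by Lemma
\ref{lem:cell} with $\bM=\bT$. For $v\in G_{y,n}$ and $t\in T_n$, let $\gamma f_v(t)$ be the
one attached to $\gamma tv$.

\begin{lem}\label{lem:measure}
The map $f_v:T_n\to T_n$ preserves Haar measure.
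\end{lem}

\begin{proof}
Let $u^{-1}\gamma tvu=\gamma f_v(t)$ with $u\in G_{y,n-b}$, and let $t'\in T_s$ with $s\ge n$.
Then
\[
 u^{-1}\gamma tt'vu=(u^{-1}t'u)\gamma f_v(t)\in\gamma f_v(t)t'\,G_{y,s+n-b}.
\]
Lemma \ref{lem:conj} gives $f_v(tt')\in f_v(t)t'\,T_{s+n-b}$. So $f_v(tt')f_v(t)^{-1}$ has the
same depth as $t'$. Hence $f_v$ induces a permutation of each finite quotient $T_n/T_s$.
\end{proof}

\subsection{Toral cosets which meet}

\begin{lem}\label{lem:key}
Let $\bS,\bS'$ be split maximal tori of $\bL_E$, let $z\in\Apt(\bS)$ and $z'\in\Apt(\bS')$, and
let $\xi,\xi'$ be linear forms on their Lie algebras. Suppose that
\[
 \xi-\xi'\in\fl^*(E)_{z,-\rho}+\fl^*(E)_{z',-\rho}.
\]
Then there are a split maximal torus $\bS_1$ with $z,z'\in\Apt(\bS_1)$, and elements $u,u'$ with
$\bS=u\bS_1u^{-1}$ and $\bS'=u'\bS_1u'^{-1}$, such that $\eta=u^{-1}\xi$ and $\eta'=u'^{-1}\xi'$
have the following properties.
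\begin{itemize}
\item[(i)] $\nu(\eta-\eta')\ge-\rho$.
\item[(ii)] The element $u$ is a product of root elements for $\bS_1$, and the factor of root
$\alpha$ has depth at least $\max(0,-\rho-\nu(\eta(H_\alpha)))$ at $z$. The same holds for
$u',\eta',z'$.
\end{itemize}
\end{lem}

\begin{proof}
Choose alcoves $C\subset\Apt(\bS)$ and $C'\subset\Apt(\bS')$ with $z\in\ol C$ and
$z'\in\ol{C'}$. Let $I,I'$ be their Iwahori subgroups, and let $\Apt(\bS_0)$ contain both
alcoves. Then $\bS=h\bS_0h^{-1}$ and $\bS'=h'\bS_0h'^{-1}$ with $h\in I$ and $h'\in I'$. Take
generic points $c\in C$ and $c'\in C'$ very close to $z$ and $z'$, and call $\alpha$ positive
if $\alpha(c-c')>0$. Then $\alpha(z-z')\ge0$ for positive $\alpha$, and we have
$I'\cap U^+\subset I$ and $I\cap B^-\subset I'$. Therefore $II'=(I\cap U^+)(I'\cap B^-)$.

Write $h^{-1}h'=v^{-1}v't$ with $v\in I\cap U^+$, $v'\in I'\cap U^-$ and $t\in I'\cap\bS_0(E)$.
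Then $g=hv^{-1}=h't^{-1}v'^{-1}$ lies in $I\cap I'$. Put $\bS_1=g\bS_0g^{-1}$, $u=gvg^{-1}$ and
$u'=gv'g^{-1}$, and transport the positive roots by $g$. The three terms of
\[
 \xi-\xi'=(u\eta-\eta)+(\eta-\eta')-(u'\eta'-\eta')
\]
lie in the positive, zero and negative weight spaces of $\bS_1$. We have $\nu_z\ge\nu_{z'}$ on
the positive part and $\nu_z\le\nu_{z'}$ on the negative part. So the hypothesis gives (i),
together with
\[
 \nu_z(u\eta-\eta)\ge-\rho,\qquad \nu_{z'}(u'\eta'-\eta')\ge-\rho .
\]

Write $u=u_1u_2\cdots$ as a product of root elements in $I$, in order of increasing height.
If $u_1$ belongs to the root $\alpha$, the component of weight $\alpha$ of $u\eta-\eta$ is
$u_1\eta-\eta$. By \eqref{eq:root}, $u_1$ has the asserted depth and stabilizes the coset
$\eta+\fl^*(E)_{z,-\rho}$. Hence $u_2u_3\cdots$ also stabilizes this coset, and we continue.
The argument for $u'$ is symmetric.
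\end{proof}

\begin{lem}\label{lem:rational}
Let $z,z'$ be $\Gamma$-fixed, and let $\bM_1\subset\bL_E$ be a connected reductive subgroup
containing a split maximal torus whose apartment contains $z$ and $z'$. Let $s>3b$. Suppose that
$k$-subgroups $\bM,\bM'$ of $\bL$ are conjugate to $\bM_1$ under $\bL(E)_{z,s}$ and
$\bL(E)_{z',s}$ respectively. Then $v^{-1}\bM v=v'^{-1}\bM'v'$ for some $v\in L_{z,s-2b}$ and
$v'\in L_{z',s-2b}$.
\end{lem}

\begin{proof}
For $\sigma\in\Gamma$ we have $\sigma\bM_1=a\bM_1a^{-1}=a'\bM_1a'^{-1}$ with
$a\in\bL(E)_{z,s}$ and $a'\in\bL(E)_{z',s}$. Choose positive roots with $\alpha(z-z')\ge0$.
Then $a'^{-1}a=u^-b^+$ with $u^-\in U^-\cap\bL(E)_{z',s}$ and $b^+\in B^+\cap\bL(E)_{z,s}$.
Both factors lie in $\bM_1$ by Lemma \ref{lem:cell}. So $a'u^-=a(b^+)^{-1}$ lies in $Q_s$ and
conjugates $\bM_1$ to $\sigma\bM_1$. By Lemmas \ref{lem:cell} and \ref{lem:descent}, some
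$Q_{s-b}$-conjugate $\bM_2$ of $\bM_1$ is $\Gamma$-stable.

Write $\bM=v\bM_2v^{-1}$ with $v\in\bL(E)_{z,s-b}$. Then $\sigma(v)v^{-1}\in\bM(E)_{z,s-b}$ by
Lemma \ref{lem:cell}. Apply Lemma \ref{lem:descent} to the group $\bM$, acting on $\bL(E)$ by
left translation. It allows us to replace $v$ by a rational element of $\bM(E)_{z,s-2b}\,v$.
The same applies to $\bM'$.
\end{proof}

\subsection{A Cartan decomposition}
For the rest of this section we fix a shape. Let $\cN$ be the subgroup of $G$ normalizing all
of $\bG^0,\dots,\bG^d$. It contains $H$.

\begin{lem}\label{lem:cartan}
There are a maximal $k$-split torus $\bA$ of $\bH$, a split maximal torus $\bS\supset\bA_E$ of
$\bH_E$, a $\Gamma$-fixed point $x\in\Apt(\bS)$, and a constant $c=O(1)$, such that
$\dist(x,y)\le cb$ and
\[
 \cN=H_x\,\Lambda\,\Omega .
\]
Here $H_x$ is the stabilizer of $x$ in $H$, $\Lambda=\{\lambda(\varpi):\lambda\in X_*(\bA)\}$,
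and $\Omega=\{\omega\in\cN:\dist(\omega x,x)\le cb\}$. The set $\Omega$ is a union of $q^{O(n)}$
left cosets of $H_{x,2m}$, and of as many right cosets.
\end{lem}

\begin{proof}
The extended building $\Bd(\bH,k)$ embeds $H$-equivariantly in $\Bd(\bH,E)^\Gamma$, in such a
way that the apartment of a maximal $k$-split torus is mapped affinely into the apartment of an
$E$-split maximal torus containing it (\cite{Rou}, \cite[Theorem 2.1.1]{La}). Let $\Bd_0$ be
the image. We claim that $\dist(gy,\Bd_0)=O(b)$ for all $g\in\cN$.

Put $\gamma'=g\gamma g^{-1}$ and $\bT'=g\bT g^{-1}\subset\bH$. Being bounded, $\gamma'$ fixes
some $x_1\in\Bd_0$ up to a central translation. By the Iwasawa decomposition, $x_1=ux_2$ with
$x_2\in\Apt(\bT')$ and $u$ in the unipotent radical of a Borel subgroup of $\bH(E)$ containing
$\bT'$. Then $u^{-1}\gamma'u\gamma'^{-1}$ fixes $x_2$. By \eqref{eq:b} and induction on the
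height, the factor of $u$ of root $\alpha$ has depth at least $-b\operatorname{ht}(\alpha)$ at
$x_2$; this is \cite[Proposition 4.2]{MS}. So $u$ fixes a point of $\Apt(\bT')$ within $O(b)$
of $x_2$, and $x_1$ is within $O(b)$ of $\Apt(\bT')$. The point $y_1\in\Apt(\bT')$ nearest to
$x_1$ is $\Gamma$-fixed, and so is $gy$. Hence $gy-y_1\in X_*(\bT')^\Gamma\otimes\mathbb R$,
and $\dist(ty_1,gy)=O(1)$ for some $t\in T'$. As $tx_1\in\Bd_0$, the claim follows.

Taking $g=1$ we find $x\in\Bd_0$ within $O(b)$ of $y$. Choose $\bA$ so that its apartment
contains $x$. Then $\Bd_0=H_x\cdot(x+X_*(\bA)\otimes\mathbb R)$. By the claim, $gx$ is within
$O(b)$ of $H_x\Lambda x$ for every $g\in\cN$. This is the decomposition.

By the Cartan decomposition of the split group $\bG(E)$, its elements moving $x$ by at most
$cb$ form $q^{O(n)}$ cosets of $\bG(E)_{x,2m}$. Finally $\cN\cap\bG(E)_{x,2m}=H_{x,2m}$ by
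Lemma \ref{lem:cell}.
\end{proof}

\subsection{The groups $J(R)$ and their unipotent parts}\label{sub:JR}
Let $\chi$ have the given shape, with $e_\chi\ne0$. For $|R|\le n$ put
\[
 J(R)=\im\wt G^0_{x,r_0/2+R}\cdots\im\wt G^{d-1}_{x,r_{d-1}/2+R}\cdot H_{x,2m}.
\]
Each factor has depth at least $2m$ and normalizes the factors to its left. So $J(R)$ is a
compact open subgroup of $G$. It is normalized by $H_x$.

Let $MN$ be the parabolic subgroup of $G$ attached to a cocharacter of $\bA$, and let $M\ol N$
be its opposite. Each group in the product above has an Iwahori factorization for this
cocharacter. This holds over $E$ because $x\in\Apt(\bS)$, and descends by uniqueness. Since
each factor normalizes the earlier ones, we obtain
\[
 J(R)=(J(R)\cap N)(J(R)\cap M)(J(R)\cap\ol N),
\]
and $J(R)\cap N$ is the product of the images of the unipotent parts of the factors.

\begin{lem}\label{lem:margin}
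There is $c_1=O(1)$ such that the following hold for $c_1b\le R\le n/2$.
\begin{itemize}
\item[(i)] $J(R)\subset J_\chi$.
\item[(ii)] $[J(-R),J(-R)]\subset J(2R)$.
\item[(iii)] $J(-R)$ fixes the restriction of $\phi$ to $J(2R)$.
\item[(iv)] $\omega(J(R)\cap N)\omega^{-1}\subset\ker\phi$ for all $\omega\in\Omega$ and all
$N$ as above.
\end{itemize}
\end{lem}

\begin{proof}
Part (i) follows from (F3) and $H_{y,m}\subset J_\chi$.

Take $v\in\wt G^i_{x,r_i/2-R}$, and $h$ in the $l$-th factor of $J(-R)$, with $l\ge i$. Then
$[h,v]\in\wt G^i$ has depth at least $r_i/2-R+2m\ge r_i/2+2R$ at $x$. This proves (ii).

For (iii), note that $\phi$ is a character on $H_{x,2m}$. So it suffices to show that
$\phi_i([h,v])=1$ when one of $v,h$ belongs to the corresponding factor of $J(2R)$. By (F3), we
may choose lower bounds $s,\mu$ for the depths of $v,h$ at $y$ such that
\[
 s\ge r_i/2-R-O(b),\qquad \mu\ge2m-O(b),
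\]
and such that $s+\mu\ge(r_i+r_l)/2+R-O(b)$ if $l<d$. Then $2s+\mu\ge r_i+b$, so (F2) gives
\[
 \phi_i([h,v])=\Psi\bigl((h^{-1}\xi_i-\xi_i)(Z)\bigr),\qquad \nu_y(Z)\ge s.
\]
For large $c_1$ we have $s+\mu\ge\max(r_l,r_i/2)+3b$. Here we use $r_l\le r_i$ if $l<d$, and
$r_d<r_i/2$ if $l=d$. By Lemma \ref{lem:inv}, the argument of $\Psi$ lies in $\cO_E$.

For (iv), put $x'=\omega x$ and $\bS'=\omega\bS\omega^{-1}\subset\bH_E$. The conjugate by
$\omega$ of $H_{x,2m}\cap N$ lifts to $\wt H_{x',2m}\subset\wt H_{y,m}$, where $\phi_d=1$. Now
let $i<d$. Choose $h_1\in\bH(E)_{y,0}$ such that $x'\in\Apt(h_1\bT h_1^{-1})$, and then
$h_2\in\bH(E)_{x',0}$ conjugating $h_1\bT h_1^{-1}$ to $\bS'$. The form $\xi'=h_2h_1\xi_i$
vanishes on the root spaces of $\bS'$. Two applications of Lemma \ref{lem:inv} with $l=d$,
together with (F3), give
\[
 \nu_y(\xi'-\xi_i)\ge-r_i/2-O(b).
\]
Let $v$ lie in the conjugate by $\omega$ of the unipotent part of $\wt G^i_{x,r_i/2+R}$. Then
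$\log v$ is represented by a sum $Z$ of root vectors for $\bS'$, with
$\nu_y(Z)\ge r_i/2+R-O(b)$. Hence $\phi_i(v)=\Psi(\xi'(Z))=1$ for large $c_1$.
\end{proof}

\section{Uniform behavior of irreducible characters}

\subsection{Main theorems}
In the statements below, $k$ is any non-archimedean local field and $\bG$ is any connected
reductive $k$-group of rank $\ell$.

\begin{thm}\label{thm:main}
There is a constant $A$, depending only on $\ell$, with the following property. Let
$\gamma\in G$ be regular and bounded, and let $\bT$ be the maximal torus containing it. There
is a positive integer $n\le A\log_q\Delta(\gamma)$ such that, for every irreducible
representation $\pi$ of $G$,
\[
 \Theta_\pi(\gamma t)=\chi_1(\gamma t)+\dots+\chi_j(\gamma t)\quad(t\in T_n),
 \qquad 0\le j\le\Delta(\gamma)^A,
\]
for some quasi-characters $\chi_1,\dots,\chi_j$ of $T$ extending the central character of
$\pi$. In particular
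\[
 |\Theta_\pi(\gamma)|\le\bigl(q^{1+\wild(G)}/D(\gamma)\bigr)^A
\]
if $\gamma$ lies in a compact subgroup, or if the central character of $\pi$ is unitary.
\end{thm}

If $\wild(G)=0$ and $D(\gamma)<1$, then $D(\gamma)\le q^{-1}$ and the last bound is at most
$D(\gamma)^{-2A}$. This covers all regular topologically unipotent elements, apart from the
trivial case where $\bG$ is a torus.

\begin{thm}\label{thm:tempered}
There is a constant $A'$, depending only on $\ell$, such that
\[
 D(\gamma)^{1/2}\,|\Theta_\pi(\gamma)|\le\Delta(\gamma)^{A'}
\]
for every irreducible tempered representation $\pi$ of $G$ and every regular $\gamma\in G$.
\end{thm}

\begin{cor}\label{cor:KST}
Fix a regular $\gamma\in G$. As $\pi$ ranges over the discrete series of $G$ with unitary
central character, $|\Theta_\pi(\gamma)|/\deg(\pi)$ is at most a constant times
$\deg(\pi)^{-1}$. In particular \cite[Conjecture 4.1]{KST1} holds for $G$.
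\end{cor}

\subsection{Reductions}
We return to the setting of \S\ref{s:construction}. We first show that $\gamma$ controls the
ramification of its torus.

\begin{lem}\label{lem:b}
One can satisfy \eqref{eq:b} with $b=O(\log_q\Delta(\gamma))$.
\end{lem}

\begin{proof}
Only $\nu(\fd_{E/E_0})$ needs to be estimated. By \cite[Ch.~IV, Proposition 4]{Se} it equals
$\sum_{\sigma\ne1}i(\sigma)$, where $\sigma$ runs over $\Gal(E/E_0)$ and
$i(\sigma)=\min_{c\in\cO_E}\nu(\sigma c-c)$.

Suppose $i(\sigma)>1$. Then $\sigma$ lies in the wild inertia group, so its order $h$ is a
power of $p$. It acts on $X^*(\bT)$ through an element $w\ne1$ of the Weyl group. The pointwise
stabilizer of the fixed space of $w$ is generated by reflections, so some root $\alpha$ is
orthogonal to that space. Then $\sum_{j<h}w^j\alpha=0$, so the unit $c=\alpha(\gamma)$
satisfies $\prod_{j<h}\sigma^jc=1$. Hence $\nu(c^h-1)\ge i(\sigma)$. Since
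$(c-1)^h\equiv c^h-1\pmod p$, we get
\[
 h\,\nu(\alpha(\gamma)-1)\ge\min(i(\sigma),\nu(p)).
\]
In characteristic $p$ we have $\nu(p)=\infty$. In characteristic zero,
$i(\sigma)\le\nu(\fd_{E/k})\le1+\nu([E:k])=O(\nu(p))$ by \cite[Ch.~III, \S6]{Se}. In both cases
$i(\sigma)=O(\nu(\alpha(\gamma)-1))$.
\end{proof}

Let $(\pi,V)$ be irreducible. The next proposition reduces Theorem \ref{thm:main} to an
estimate for dimensions.

\begin{prop}\label{prop:fourier}
For every character $\chi$ of $T_n$,
\[
 \int_{T_n}\Theta_\pi(\gamma t)\ol{\chi(t)}\,dt=\tr(\pi(\gamma)\mid e_\chi V).
\]
\end{prop}

\begin{proof}
Define functions on $\gamma G_{y,n}$ by $F_0=\Theta_\pi$ and
\[
 F_{i+1}(g)=\int_{\wt G^i_{y,s_i}}F_i(gv)\ol{\phi_i(v)}\,dv\qquad(0\le i\le d),
\]
and put $a_i=\int_{T_n}F_i(\gamma t)\ol{\chi(t)}\,dt$. The two sides of the proposition are
$a_0$ and $a_{d+1}$.

By \eqref{eq:fix}, $F_i$ is invariant under conjugation by the image of $\wt G^i_{y,s_i-b}$.
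Let $v\in\wt G^i_{y,s_i}$. Lemma \ref{lem:conj} for $\wt\bG^i$ gives
$F_i(\gamma tv)=F_i(\gamma f_v(t))$, where $f_v(t)=tt'$ with $t'\in\wt T^i_{s_i}$. Moreover
$\chi(t')=\phi_i(v)$. For $i<d$ this holds because $2s_i-3b=r_i+b$, and for $i=d$ both sides
equal $1$. Therefore
\[
 a_{i+1}=\iint F_i(\gamma f_v(t))\,\ol{\chi(f_v(t))}\,dt\,dv=a_i
\]
by Lemma \ref{lem:measure}.
\end{proof}

\subsection{Main estimates}\label{sub:estimates}
Fix a shape, with the objects of Lemma \ref{lem:cartan}. Let $\chi,\chi'$ have this shape, with
$e_\chi,e_{\chi'}\ne0$. Objects attached to $\chi'$ carry a prime. We say that $g\in G$
\emph{intertwines at level $R$} if
\[
 \phi(j)=\phi'(g^{-1}jg)\qquad\text{for all }j\in J(R)\cap gJ'(R)g^{-1}.
\]
Put $R_0=c_1b$.

\begin{prop}\label{prop:intertwine}
There is $R_1=O(b)$, independent of $\chi$ and $\chi'$, with $R_1\ge R_0$, such that every $g$
which intertwines at level $R_0$ lies in $J(-R_1)\,\cN\,J'(-R_1)$.
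\end{prop}

\begin{proof}
Suppose that $g$ normalizes $\bG^0,\dots,\bG^i$ for some $i<d$, and that it intertwines at a
level $R=O(b)$ with $R\ge R_0$. We will find $R'\ge R$ of size $O(b)$, and elements
$j\in G^i\cap J(-R')$ and $j'\in G^i\cap J'(-R')$, such that $jgj'$ normalizes $\bG^{i+1}$.
This element still normalizes $\bG^0,\dots,\bG^i$. By Lemma \ref{lem:margin}(ii) and (iii), it
intertwines at level $2R'$. As $d=O(1)$, the proposition follows by induction.

Put $\bL=\wt\bG^i$, on which $g$ acts by a $k$-automorphism, and put $r=\max(r_i,r'_i)$. Take
$s=r/2+O(b)$, with $s\ge r/2+b$, so large that $L_{y,s}\subset L_{x,r/2+R}$. Form $Q_s$ and
$\fq_s$ for the points $y$ and $gy$. For $v\in Q_s^\Gamma$ we have
$\phi_i(v)=\phi'_i(g^{-1}vg)$. By Corollary \ref{cor:log}, $\psi\circ(\xi_i-g\xi'_i)$ is
trivial on $\fq_s^\Gamma$. By \eqref{eq:lattice}, $\xi_i-g\xi'_i$ maps $\fq_{s+b}$ into $\cO_E$.
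Decomposing into weight spaces for an apartment containing $y$ and $gy$, we get
\[
 \xi_i-g\xi'_i\in\fl^*(E)_{y,-\rho}+\fl^*(E)_{gy,-\rho},\qquad \rho=s+2b .
\]

Apply Lemma \ref{lem:key} to the tori $\wt\bT^i$ and $g\wt\bT^ig^{-1}$, obtaining
$\bS_1,u,u',\eta,\eta'$. By \eqref{eq:xi}, one of $\eta,\eta'$ has valuation at most $-r$.
Since $r>16n$, we have $-r+\beta_i<-\rho\le\nu(\eta-\eta')$. It follows that
$\nu(\eta)=\nu(\eta')$, and that the rule \eqref{eq:Phi} gives the same set of roots $\Phi_1$
for $\eta$ and for $\eta'$.

Let $\bM_1$ be generated by $\bS_1$ and the root groups indexed by $\Phi_1$. Let
$\bM\subset\bL$ be generated by $\wt\bT^i$ and the root groups indexed by $\Phi^{i+1}$. Then
$u\bM_1u^{-1}=\bM$ and $u'\bM_1u'^{-1}=g\bM g^{-1}$. By Lemma \ref{lem:key}(ii), the factors of
$u$ whose roots are outside $\Phi_1$ have depth at least
\[
 s'=r-\rho-\beta_i=r/2-O(b)
\]
at $y$. As $\bL(E)_{y,s'}$ is normal in $\bL(E)_{y,0}$, we get $u\in\bL(E)_{y,s'}\bM_1(E)$.
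Likewise $u'\in\bL(E)_{gy,s'}\bM_1(E)$.

Lemma \ref{lem:rational} now gives $v\in L_{y,s'-2b}$ and $v'\in L_{gy,s'-2b}$ such that
$vv'^{-1}g$ normalizes $\bM$. It then normalizes $\bG^{i+1}$, which is the product of the image
of $\bM$ and the central torus of $\bG^i$. Take for $j$ and $j'$ the images of $v$ and
$g^{-1}v'^{-1}g$. Both of these elements lie in $L_{y,s'-2b}$, so (F3) provides $R'$.
\end{proof}

Write
\[
 J^+=J(-R_1)\ \supset\ J=J(R_0)\ \supset\ J^-=J(2R_1).
\]
By Lemma \ref{lem:margin}(ii), these are normal subgroups of $H_xJ^+$. The index of $J$ in
$H_xJ^+$ is $q^{O(n)}$, as one sees factor by factor. Let $e$ be the idempotent of
$(J,\phi)$, so that $e_\chi V\subset eV$. If $ege'$ is nonzero on $V$, then $g$ intertwines at
level $R_0$. By Proposition \ref{prop:intertwine} and Lemma \ref{lem:cartan}, we can then write
\begin{equation}\label{eq:g}
 g=h\,u\,a\,\omega\,u',\qquad
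 h\in H_x,\ u\in J^+,\ a\in\Lambda,\ \omega\in\Omega,\ u'\in J'^+ .
\end{equation}

\begin{prop}\label{prop:number}
At most $q^{O(n)}$ characters $\chi$ of the given shape have $e_\chi V\ne0$.
\end{prop}

\begin{proof}
Fix one such character $\chi$, and let $\chi'$ be another. By irreducibility, $ege'\ne0$ on $V$
for some $g$. Write $g$ as in \eqref{eq:g}. By Lemma \ref{lem:margin}(iii), $ha\omega$
intertwines at level $2R_1$.

Consider the characters $j\mapsto\phi(hjh^{-1})$ and $j\mapsto\phi'(\omega^{-1}j\omega)$ of
$H_{x,3m}$. Both arguments lie in $H_{x,2m}\subset J^-\cap J'^-$. The two characters agree on
the centralizer of $\bA$, because $ha\omega$ intertwines. They are trivial on the unipotent
parts, by Lemma \ref{lem:margin}(iv). By the Iwahori factorization they are equal. Hence
\[
 \chi'(t)=\phi\bigl(h\omega\,t\,(h\omega)^{-1}\bigr)\qquad(t\in T_{4m}).
\]
The right side depends only on the coset $H_{x,2m}h\omega\subset\Omega$. There are $q^{O(n)}$
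such cosets, and $[T_n:T_{4m}]\le q^{O(n)}$.
\end{proof}

For the dimension estimate we need the lemma of Kazhdan used in \cite{Be}; see
\cite[Lemma 4.10]{BZ}. It states that a commutative algebra of complex $\mu\times\mu$ matrices,
generated by the identity and $l\ge1$ other elements, has dimension at most $\mu^{2-2^{1-l}}$.

\begin{prop}\label{prop:dimension}
We have $\dim eV\le q^{O(n)}$.
\end{prop}

\begin{proof}
Let $\mu=\dim eV$, which is finite by admissibility. By Burnside's theorem, $\End(eV)$ is
spanned by the operators $ege$ with $g$ as in \eqref{eq:g}, where now $\chi'=\chi$. Up to a
scalar, $ege$ depends only on $a$ and the cosets $Jhu$ and $\omega u'J$. So we may restrict
$(h,u,\omega,u')$ to a set of size $q^{O(n)}$. We fix such a quadruple and let $a$ vary.

\smallskip
(1) The weights of $\bA$ on the Lie algebra of $\bG$ cut $X_*(\bA)\otimes\mathbb R$ into $O(1)$
closed cones. The lattice points of each cone are generated, as a monoid, by $l=O(1)$ elements
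$\lambda_1,\dots,\lambda_l$. So we can write $a=\prod_i\lambda_i(\varpi)^{n_i}$ with $n_i\ge0$.
Let $R_2=O(b)$ be a sufficiently large integer, and put
\[
 I=\{i:n_i\ge2R_2\},\qquad a_0=\prod_{i\in I}\lambda_i(\varpi)^{R_2},\qquad
 a_1=a_0\prod_{i\notin I}\lambda_i(\varpi)^{n_i}.
\]
Then $a=a_0a'a_1$, with $a'$ in the monoid $\Lambda_I$ generated by the $\lambda_i(\varpi)$ for
$i\in I$. There are at most $q^{O(n)}$ choices for the cone, $I$ and $a_1$. We fix these as
well.

Let $MN$ be the parabolic subgroup attached to $\sum_{i\in I}\lambda_i$, and write
$J=J_NJ_MJ_{\ol N}$ for the Iwahori factorization. Each weight has constant sign on the cone.
Hence $\Lambda_I$ is central in $M$, and conjugation by any $\lambda_i(\varpi)$ does not lower
depths in $N$. Conjugation by $a_0$ raises depths in $N$ by at least $R_2$, and conjugation by
$a_1^{-1}$ does the same in $\ol N$. For large $R_2$, (F3) and Lemma \ref{lem:margin}(iv) give
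\begin{equation}\label{eq:contract}
 a_0J_Na_0^{-1}\subset J^-\cap N,\qquad
 (a_1\omega)^{-1}J_{\ol N}(a_1\omega)\subset J^-\cap\ker\phi .
\end{equation}

\smallskip
(2) For $v\in H_xJ^+$ let $\phi^v$ be the character $j\mapsto\phi(vjv^{-1})$ of $J$. Write
$u=u_Nu_{\ol N}u_M$ in $J^+$. Let $f$ be the idempotent of $(J,\phi^{hu_M})$. It is conjugate
to $e$, so
\[
 \dim fV=\mu .
\]
By Lemma \ref{lem:margin}(iv), $\phi^h$ is trivial on $J_N$ and $J_{\ol N}$, and hence so is
$\phi^{hu_M}$. Thus $f=f_Nf_Mf_{\ol N}$, where $f_N$ and $f_{\ol N}$ are the Haar measures of
$J_N$ and $J_{\ol N}$, and $f_M$ is the idempotent of $(J_M,\phi^{hu_M})$. For
$a'\in\Lambda_I$ we have $a'J_Na'^{-1}\subset J_N$ and $a'^{-1}J_{\ol N}a'\subset J_{\ol N}$.
Therefore
\begin{equation}\label{eq:comm}
 fa'f=f_Nf_M\,a'f_{\ol N},\qquad (fa'f)(fa''f)=fa'a''f\qquad(a',a''\in\Lambda_I).
\end{equation}
So the operators $fa'f$ span a commutative subalgebra of $\End(fV)$ with at most $l$
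generators.

\smallskip
(3) We claim that $\phi^{hu}=\phi^{hu_M}$ on $J_M$. The group $J^0=J^-\cap\ker\phi^h$ is normal
in $J^+$ by Lemma \ref{lem:margin}(iii). By parts (ii) and (iv) of that lemma,
\[
 [J^+\cap N,\,J_M]\subset J^-\cap N\subset J^0,
\]
and likewise for $\ol N$. So $u_N$ and $u_{\ol N}$ centralize $J_M$ modulo $J^0$. Since $u_M$
normalizes $J_M$, the claim follows.

By the claim and the first inclusion in \eqref{eq:contract}, we have
$e\,hua_0=e\,hua_0\,f_Nf_M$. By the second inclusion, and since $u'$ normalizes
$J^-\cap\ker\phi$, we have $a_1\omega u'e=f_{\ol N}\,a_1\omega u'e$. With \eqref{eq:comm} this
gives
\[
 ege=(e\,hua_0)\,(fa'f)\,(a_1\omega u'e).
\]

\smallskip
(4) The outer factors do not depend on $a'$. By Kazhdan's lemma, as $a'$ varies these operators
span a space of dimension at most $\mu^{2-2^{1-l}}$. Summing over the choices that were fixed,
we find
\[
 \mu^2\le q^{O(n)}\mu^{2-2^{1-l}} .
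\]
As $l=O(1)$, this gives $\mu\le q^{O(n)}$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $b$ as in Lemma \ref{lem:b}, so that $n=O(\log_q\Delta(\gamma))$. The group
$T^{\mathrm b}$ acts on
\[
 W=\bigoplus_\chi e_\chi V,
\]
where $\chi$ runs over the characters of $T_n$. There are $O(1)$ shapes, so Propositions
\ref{prop:number} and \ref{prop:dimension} give
$\dim W\le q^{O(n)}\le\Delta(\gamma)^{O(1)}$. The function $t\mapsto\Theta_\pi(\gamma t)$ is
locally constant on $T_n$. By Fourier inversion and Proposition \ref{prop:fourier},
\[
 \Theta_\pi(\gamma t)=\sum_\chi\tr(\pi(\gamma)\mid e_\chi V)\,\chi(t)=\tr(\gamma t\mid W).
\]
Take for $\chi_1,\dots,\chi_j$ extensions to $T$ of the composition factors of $W$. If $\gamma$
lies in a compact subgroup, their values at $\gamma$ are roots of unity. If the central
character is unitary, they are unitary on $T^{\mathrm b}$, which is compact modulo the center.
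\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tempered} and Corollary \ref{cor:KST}]
Let $P=MN$ be the parabolic subgroup in which $M$ has the roots with $|\alpha(\gamma)|=1$ and
$N$ has those with $|\alpha(\gamma)|<1$. Then $\gamma$ is bounded in $M$, and
$D(\gamma)=D_M(\gamma)\delta_P(\gamma)^{-1}$. Casselman's theorem (\cite{Ca}; see \cite{MS} for
arbitrary characteristic) states that $\Theta_\pi(\gamma)$ is the value at $\gamma$ of the
character of the unnormalized Jacquet module $\pi_N$. In terms of the normalized Jacquet module
$r_P\pi$,
\[
 D(\gamma)^{1/2}\Theta_\pi(\gamma)=D_M(\gamma)^{1/2}\Theta_{r_P\pi}(\gamma).
\]

The length of $r_P\pi$ is $O(1)$. Indeed $\pi$ embeds in a representation induced from an
irreducible supercuspidal. By the geometric lemma, the Jacquet module of the latter is filtered
by $O(1)$ representations of the same kind, and each of these has length bounded in terms of
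the Weyl group \cite[Ch.~VI]{Re}.

Let $\tau$ be a composition factor of $r_P\pi$. Some positive power of $\gamma$ is the product
of a compact element of $T$ and an element $a$ of the split center of $M$, with
$|\alpha(a)|\le1$ for the roots of $N$. Since $\pi$ is tempered, the central character of
$\tau$ has absolute value at most $1$ at $a$, by Casselman's criterion
\cite[Proposition III.2.2]{Wa}. So the quasi-characters which Theorem \ref{thm:main} attaches
to $\tau$ satisfy $|\chi_i(\gamma)|\le1$. We have $\wild(M)\le\wild(G)$, and hence
$\Delta_M(\gamma)\le\Delta(\gamma)$. Thus $|\Theta_\tau(\gamma)|\le\Delta(\gamma)^A$.

Since $D_M(\gamma)\le1$ and $\Delta(\gamma)\ge2$, the theorem follows. The corollary follows
because discrete series with unitary central character are tempered.
\end{proof}

\section{Further remarks}

\subsection{What cannot be improved}
The value $\kappa=1$ in \eqref{eq:KST} is best possible. For $\mathrm{SL}_2$ with $p$ large, the
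Sally--Shalika formula recalled in \cite[Appendix A]{KST1} gives
$D(\gamma)^{1/2}|\Theta_\pi(\gamma)|=|\varphi(\gamma)+\varphi(\gamma^{-1})|$, where $\gamma$ is
a fixed regular element of an unramified elliptic torus and $\pi$ is attached to a sufficiently
deep character $\varphi$ of that torus. These values do not tend to zero.

The factor $q$ cannot be dropped from the bound on the \emph{number} of characters in Theorem
\ref{thm:main}. Let $\gamma\in\mathrm{PGL}_2(k)$ be an unramified elliptic element of odd prime
order $h$ dividing $q+1$. Then $D(\gamma)=1$, and the Steinberg character has value $-1$ at
$\gamma$. Writing $-1$ as a sum of $h$-th roots of unity requires at least $h-1$ terms.

\subsection{What is not proved here}\label{sub:open}
The strongest estimate proposed in \cite[\S5.4]{KST1} is that
$D(\gamma)^{1/2}|\Theta_\pi(\gamma)|$ be bounded as both $\pi$ and $\gamma$ vary, with $\gamma$
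in a bounded set. Our theorems fall short of this. The exponent $A$ is effectively computable
but large, because the proof treats all roots as if they were as singular at $\gamma$ as the
worst one, and because Kazhdan's lemma is wasteful. The natural goal is the exponent $1/2$ over
all local fields, with a constant controlled as in \eqref{eq:intro}.

We also leave undecided whether $\wild(G)$ can be removed from \eqref{eq:intro}, and whether,
when $D(\gamma)=1$, the factor $q^A$ in the bound for $|\Theta_\pi(\gamma)|$ can be replaced by
a constant depending only on the rank.

\begin{thebibliography}{GLMS}

\bibitem[AR]{AR} J.~D. Adler and A.~Roche, \emph{An intertwining result for $p$-adic groups},
Canad. J. Math. \textbf{52} (2000), 449--467.

\bibitem[AGKS]{AGKS} A.~Aizenbud, D.~Gourevitch, D.~Kazhdan and E.~Sayag, \emph{Truncated
orbital integrals bound the character for tempered representations of
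$\mathbf G(\mathbb F_\ell((t)))$}, arXiv:2612.24303.

\bibitem[Be]{Be} J.~Bernstein, \emph{All reductive $p$-adic groups are tame}, Funct. Anal.
Appl. \textbf{8} (1974), 91--93.

\bibitem[BZ]{BZ} J.~Bernstein and A.~Zelevinsky, \emph{Representations of the group $GL(n,F)$
where $F$ is a non-archimedean local field}, Russian Math. Surveys \textbf{31} (1976), no.~3,
1--68.

\bibitem[BT]{BT} A.~Borel and J.~Tits, \emph{Groupes r\'eductifs}, Publ. Math. IH\'ES
\textbf{27} (1965), 55--150.

\bibitem[Ca]{Ca} W.~Casselman, \emph{Characters and Jacquet modules}, Math. Ann. \textbf{230}
(1977), 101--105.

\bibitem[Fr]{Fr} M.~Fr\k{a}czyk, \emph{Strong limit multiplicity for arithmetic hyperbolic
surfaces and $3$-manifolds}, Invent. Math. \textbf{224} (2021); arXiv:1612.05354.

\bibitem[GLMS]{GLMS} I.~Glazer, E.~Lapid, Z.~Mao and M.~Shusterman, \emph{Linear support bounds
for supercuspidal matrix coefficients of $p$-adic groups}, arXiv:2611.27688.

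\bibitem[HC]{HC} Harish-Chandra, \emph{A submersion principle and its applications}, Proc.
Indian Acad. Sci. Math. Sci. \textbf{90} (1981), 95--102.

\bibitem[Ho]{Ho} R.~Howe, \emph{Tamely ramified supercuspidal representations of $Gl_n$},
Pacific J. Math. \textbf{73} (1977), 437--460.

\bibitem[Ka]{Ka} T.~Kaletha, \emph{Regular supercuspidal representations}, J. Amer. Math. Soc.
\textbf{32} (2019), 1071--1170.

\bibitem[KST1]{KST1} J.-L. Kim, S.~W. Shin and N.~Templier, \emph{Asymptotics and local
constancy of characters of $p$-adic groups}, in Families of Automorphic Forms and the Trace
Formula, Springer, 2016; arXiv:1602.01758.

\bibitem[KST2]{KST2} J.-L. Kim, S.~W. Shin and N.~Templier, \emph{Asymptotic behavior of
supercuspidal representations and Sato--Tate equidistribution for families}, Adv. Math.
\textbf{362} (2020); arXiv:1610.07567.

\bibitem[La]{La} E.~Landvogt, \emph{Some functorial properties of the Bruhat--Tits building},
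J. Reine Angew. Math. \textbf{518} (2000), 213--241.

\bibitem[MS]{MS} R.~Meyer and M.~Solleveld, \emph{Characters and growth of admissible
representations of reductive $p$-adic groups}, J. Inst. Math. Jussieu \textbf{11} (2012),
289--331.

\bibitem[MP]{MP} A.~Moy and G.~Prasad, \emph{Unrefined minimal $K$-types for $p$-adic groups},
Invent. Math. \textbf{116} (1994), 393--408.

\bibitem[Re]{Re} D.~Renard, \emph{Repr\'esentations des groupes r\'eductifs $p$-adiques}, Cours
Sp\'ecialis\'es 17, Soc. Math. France, 2010.

\bibitem[Ro]{Ro} A.~Roche, \emph{Types and Hecke algebras for principal series representations
of split reductive $p$-adic groups}, Ann. Sci. \'Ecole Norm. Sup. \textbf{31} (1998), 361--413.

\bibitem[Rou]{Rou} G.~Rousseau, \emph{Immeubles des groupes r\'eductifs sur les corps locaux},
th\`ese, Universit\'e Paris-Sud, 1977.

\bibitem[Se]{Se} J.-P. Serre, \emph{Local Fields}, Graduate Texts in Mathematics 67, Springer,
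1979.

\bibitem[Sz]{Sz} A.~Szumowicz, \emph{Uniform bounds on the Harish-Chandra characters},
arXiv:2303.01752.

\bibitem[Wa]{Wa} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques
(d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu \textbf{2} (2003), 235--333.

\bibitem[Yu]{Yu} J.-K. Yu, \emph{Construction of tame supercuspidal representations}, J. Amer.
Math. Soc. \textbf{14} (2001), 579--622.

\end{thebibliography}

\end{document}
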